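\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nov}{Nov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{clly}[theorem]{Corollary}
\newtheorem*{thmquote}{Theorem}
\newtheorem*{cllyquote}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{introdef}{Definition}
\newtheorem*{cnv}{Conventions}
\title{Profinite degree and the volume of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
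\begin{document}
\maketitle

\begin{abstract}
A homomorphism between the profinite completions of two closed aspherical
3-manifold groups has a degree, which a priori is a profinite integer. We prove
that if the target has positive simplicial volume, then this degree is an
ordinary integer and obeys Gromov's inequality. Between hyperbolic manifolds of
equal volume, every homomorphism of non-zero degree is an isomorphism. This
yields a one-sided form of profinite rigidity: a closed hyperbolic 3-manifold is
the unique one of least volume among those having at least its oriented finite
quotients. We also give a profinite homomorphism of degree one between manifolds
which admit no map of non-zero degree.
\end{abstract}

\section{Introduction}
The finite quotients of a 3-manifold group can be listed by a machine, and two
manifolds can be told apart by finding an entry of one list which is missing
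from the other. Profinite rigidity asks whether such an entry must exist. One
may ask for more: can the lists \emph{compare} two manifolds? Mere containment
of lists says little, since a group with a large free quotient has all the
finite quotients of a given group. We therefore record the fundamental class as
well, as in \cite{SW}.

\begin{introdef}
An \emph{oriented quotient} of a closed oriented 3-manifold $M$ is a pair
$(Q,\tau)$, where $Q$ is a finite group and $\tau\in H_3(Q;\Z)$ is the image of
$[M]$ under some surjection $\pi_1M\to Q$.
\end{introdef}

If there is a map $M\to N$ of degree one, then every oriented quotient of $N$ is
one of $M$. By theorems of Gromov and Thurston \cite[Chapter 6]{Thu78} such a
map forces the inequality $\|M\|\geq\|N\|$ of simplicial volumes, and between
hyperbolic manifolds of equal volume it is homotopic to an isometry. We ask
whether the finite quotients alone force these conclusions. For aspherical $N$,
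any homomorphism $\widehat{\pi_1M}\to\widehat{\pi_1N}$ has a \emph{degree} in
$\hat\Z$, and containment of the lists of oriented quotients amounts to the
existence of a homomorphism of degree one.

For \emph{isomorphisms} of profinite completions a great deal is known. Wilton
and Zalesskii \cite{WZ17,WZ19} showed that they preserve the geometry and the
JSJ decomposition. Wilkes \cite{Wil} classified closed Seifert fibre spaces by
their profinite completions. His proof turns on the profinite degree of an
automorphism of the base orbifold, and degrees other than $\pm1$ account for the
non-rigid examples of Hempel \cite{Hem}. Liu \cite{Liu23} proved that only
finitely many hyperbolic manifolds share a profinite completion. In \cite{Liu25}
he deduced the profinite invariance of volume from a conjecture on $p$-adic
regulators. Regularity of isomorphisms was studied further by Xu \cite{Xu25},
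using their degree, and by Hanany \cite{Han}. Finally Xu \cite{Xu26} proved that
lattices in $\mathrm{PSL}_2(\C)$ are profinitely rigid among themselves; see
also Hou \cite{Hou}.

In this paper we treat arbitrary homomorphisms.

\begin{thmquote}
Let $M,N$ be closed oriented 3-manifolds, with $N$ aspherical and $\|N\|>0$, and
let $\Phi:\widehat{\pi_1M}\to\widehat{\pi_1N}$ be a continuous homomorphism.
Then:
\begin{itemize}
\item $\deg\Phi$ is an integer, and $|\deg\Phi|\cdot\|N\|\leq\|M\|$;
\item if $M$ and $N$ are hyperbolic of equal volume and $\deg\Phi\neq0$, then
$\Phi$ is an isomorphism.
\end{itemize}
\end{thmquote}

Some hypothesis on $N$ is needed, as every profinite integer is a degree when
$M=N=\Sigma\times S^1$. The proof does not use \cite{Xu26}. Combining the two
results gives the following.

\begin{cllyquote}
Let $M,N$ be closed oriented hyperbolic 3-manifolds. If every oriented quotient
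of $N$ is an oriented quotient of $M$, then either $\vol M>\vol N$ or $M$ is
isometric to $N$.
\end{cllyquote}

One might hope to obtain the theorem by replacing $\Phi$ with a map of
manifolds, as can be done for isomorphisms of hyperbolic manifolds. This is
impossible.

\begin{thmquote}
There are a closed aspherical 3-manifold $M$ and a closed hyperbolic 3-manifold
$N$ such that some homomorphism $\widehat{\pi_1M}\to\widehat{\pi_1N}$ has degree
one, while every map $M\to N$ has degree zero.
\end{thmquote}

One part of the classical picture is not settled here. We do not know whether a
homomorphism between hyperbolic manifolds with
$\vol M=|\deg\Phi|\vol N$ and $|\deg\Phi|>1$ must come from a covering.

\begin{cnv}
The following conventions are in force throughout.
\begin{itemize}
\item $M$ and $N$ are closed, connected, oriented 3-manifolds, with $G=\pi_1M$
and $\Gamma=\pi_1N$.
\item Homomorphisms of profinite groups are continuous. The components of
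$d\in\hat\Z=\prod\Z_\ell$ are written $d_\ell$.
\item $v_3$ is the volume of the regular ideal tetrahedron. For irreducible $N$,
$v_3\|N\|$ is the total volume of the hyperbolic pieces.
\item $x_N$ is the Thurston norm on $H^1(N;\R)$. A class is \emph{fibred} if it
is represented by a nowhere vanishing closed 1-form.
\item Cohomology of schemes is \'etale, and $\bar\Q\subset\C$.
\end{itemize}
\end{cnv}

\section{Preliminaries}
\subsection{Degree}
Let $N$ be aspherical. Since 3-manifold groups are good (see
\cite[Section 3]{Wil}), the group
$H_3(\hat\Gamma;\hat\Z)=\varprojlim H_3(Q;\Z)$, where $Q$ runs over the finite
quotients of $\Gamma$, is a free $\hat\Z$-module with basis $[N]$.

\begin{defn}
The \emph{degree} of $\Phi:\hat G\to\hat\Gamma$ is the element of $\hat\Z$ such
that $\Phi_*[M]=(\deg\Phi)[N]$.
\end{defn}

\begin{lem}\label{degree}
Let $N'\to N$ be a cover of degree $n$, with group $\Gamma'$.
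\begin{enumerate}
\item Let $M_1,\dots,M_r$ be the components of the cover of $M$ given by the
action of $G$ on $\hat\Gamma/\hat\Gamma'$. The induced homomorphisms
$\Phi_j:\widehat{\pi_1M_j}\to\hat\Gamma'$ satisfy $\sum\deg\Phi_j=\deg\Phi$.
\item If $\Phi(\hat G)\subseteq\hat\Gamma'$ then $n$ divides $\deg\Phi$. Hence
homomorphisms of degree $\pm1$ are surjective.
\item There is a homomorphism $\hat G\to\hat\Gamma$ of degree one if and only if
every oriented quotient of $N$ is one of $M$.
\end{enumerate}
\end{lem}
\begin{proof}
The first part is naturality of the transfer, and the second holds because
$[N']$ maps to $n[N]$. This also gives one direction of the third. For the
other, consider for each finite quotient $Q$ of $\Gamma$ the surjections
$G\to Q$ carrying $[M]$ to the image of $[N]$. These form an inverse system of
non-empty finite sets, and a point of the limit is the required homomorphism.
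\end{proof}

\subsection{Specialising cohomology classes}
The following consequence of Chebotarev's theorem will be used twice. Arguments
of this kind are familiar from the `support problem'; for $K$-groups see
\cite{BGK,CGZ}.

\begin{lem}\label{cheb}
Let $X$ be a normal integral scheme of finite type over $\Z$ and of positive
dimension, and let $r\geq1$. For $1\leq j\leq s$ let $\ell_j$ be a prime
invertible on $X$, and let $\xi_j\in H^1(X;\Z_{\ell_j}(r))$ have infinite order.
Then there is a closed point of $X$ at which every $\xi_j$ is non-zero.
\end{lem}
\begin{proof}
Regard the $\xi_j$ as continuous cocycles on $\Pi=\pi_1X$. Let $\Pi_0$ be the
common kernel of the $\ell_j$-adic cyclotomic characters. The abelian group
$\Pi/\Pi_0$ contains a Frobenius element, which acts on the coefficients by some
integer $q^r>1$. So $H^1(\Pi/\Pi_0;\Z_{\ell_j}(r))$ is killed by $q^r-1$, and
$\xi_j$ restricts to a non-zero homomorphism $\Pi_0\to\Z_{\ell_j}$. Its kernel
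has Haar measure zero. Hence there are $h\in\Pi_0$ and $n$ with
$\xi_j(h)\not\equiv0$ modulo $\ell_j^n$ for every $j$.

The cocycles and characters map $\Pi$ to the finite group
$\prod_j\Z/\ell_j^n\rtimes(\Z/\ell_j^n)^\times$. By Chebotarev's theorem
\cite{Ser}, some closed point has a Frobenius element with the same image as
$h$. This element acts trivially on $\Z/\ell_j^n(r)$ and $\xi_j$ does not vanish
on it, so the restricted class is non-zero.
\end{proof}

\subsection{Monomials with profinite exponents}\label{monomials}
Let $A=\Z^b$, and write elements of its group ring as Laurent polynomials in
$z_1,\dots,z_b$. A \emph{binomial} is a unit multiple of $1-cz^a$, with $c\neq0$
and $a\neq0$. Over an algebraically closed field, an irreducible $f$ is a
binomial exactly when some $z^a$ with $a\neq0$ is constant on $\{f=0\}$.

Let $\cO$ be the valuation ring of $\bar\Q_p$. A character
$\chi:A\to\cO^\times$ takes values in a finite extension of $\Q_p$, so extends
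continuously to $\hat A$. Thus if $A\leq\Lambda\leq\hat A$, elements of
$\bar\Q_p[\Lambda]$ can be evaluated at $\chi$. Note that $\hat A/A$ is
torsion-free. The differential step in the next proof is the classical argument
of Kolchin and Ostrowski \cite{Kol}.

\begin{prop}\label{indep}
Let $f\in\cO[A]$ be irreducible over $\bar\Q_p$. Suppose that its reduction
$\bar f\in\bar\F_p[A]$ is non-zero and has an irreducible factor $\bar f_1$
which is not a binomial. If $g\in\bar\Q_p[\Lambda]$ vanishes at every
$\chi:A\to\cO^\times$ with $f(\chi)=0$, then $f$ divides $g$.
\end{prop}
\begin{proof}
Note that $f$ is not a binomial. Let $V=\{f=0\}$, and call a point of $V$
integral if its coordinates lie in $\cO^\times$. Every zero of $\bar f$ lifts to
an integral point, since $\cO[A]/(f)$ is flat over $\cO$. The lift may be taken
in any non-empty Zariski open $V^0\subseteq V$, because $V^0$ is $p$-adically
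dense in $V$. In particular integral points are Zariski dense.

Put $e_\lambda(\chi)=\chi(\lambda)$. If $f$ does not divide $g$, then collecting
terms gives a relation $\sum_{\lambda\in S}g_\lambda e_\lambda=0$ on the
integral points of some $V^0$. Here $S$ is non-empty, its elements are distinct
modulo $A$, and the $g_\lambda$ are non-zero rational functions on $V$. Choose
such a relation with $|S|$ minimal. Then $|S|\geq2$, and we may assume that
$0\in S$, that $g_0=1$ and that $V^0$ is smooth.

The function $e_\lambda$ is locally analytic, with
$de_\lambda=e_\lambda\omega_\lambda$, where
$\omega_\lambda=\sum_j\lambda_{p,j}\,dz_j/z_j$ and
$\lambda_p\in\Z_p^b$ is the $p$-component of $\lambda$. Differentiating the
relation along a rational vector field gives a shorter one. Therefore
$dg_\lambda/g_\lambda=-\omega_\lambda$ for all $\lambda$. Taking residues gives
$\sum_j\lambda_{p,j}v(z_j)\in\Z$ for each divisorial valuation $v$ on a normal
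projective model of $V$. The vectors $(v(z_j))_j$ span $\Q^b$, as no non-trivial
monomial is constant on $V$. Hence $\lambda_p\in\Q^b$.

Choose $q\geq1$ with $a_\lambda=q\lambda_p\in A$ for all $\lambda\in S$, and put
$\nu_\lambda=q\lambda-a_\lambda$. This has trivial $p$-component, and is
non-zero if $\lambda\neq0$. The function $g_\lambda^qz^{a_\lambda}$ has zero
differential, so is a constant $c_\lambda^q$. At an integral point $\chi$ of
$V^0$ our relation now reads
\[1+\sum_{\lambda\neq0}c_\lambda\zeta_\lambda=0,\qquad
\zeta_\lambda^q=\chi(\nu_\lambda),\]
where the $\zeta_\lambda$ are roots of unity. An equation of this shape has only
finitely many solutions in roots of unity with no proper vanishing subsum
\cite{Eve}. Apply this to a minimal vanishing subsum containing the term $1$. We
obtain $m\geq1$, independent of $\chi$, such that $\chi(m\nu_\lambda)=1$ for
some $\lambda\neq0$. So every zero $\bar\chi:A\to\bar\F_p^\times$ of $\bar f$
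kills one of the non-zero elements $m\nu_\lambda$.

Choose a non-zero component $\nu'_\lambda\in A\otimes\Z_{\ell_\lambda}$ of each
of them; necessarily $\ell_\lambda\neq p$. Let $X$ be a smooth affine open
subset of $\{\bar f_1=0\}$, defined over a finite field. As $\bar f_1$ is not a
binomial, $A$ embeds in the finitely generated group of units on $X$. By Kummer
theory $\nu'_\lambda$ defines a class of infinite order in
$H^1(X;\Z_{\ell_\lambda}(1))$, whose value at a closed point $\bar\chi$ is
$\bar\chi(\nu'_\lambda)$. This contradicts Lemma \ref{cheb}.
\end{proof}

\section{Volumes of representations}
A representation $\sigma:G\to\SL_2(\C)$ has a volume $\vol(\sigma)$, the
integral over $M$ of the pullback of the volume form under an equivariant map
$\tilde M\to\mathbb H^3$. We use the following facts; see \cite{Dun,Rez}.
\begin{itemize}
\item $|\vol(\sigma)|\leq v_3\|M\|$.
\item Volume is constant on each connected component of $\Hom(G,\SL_2(\C))$. So
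it takes finitely many values, each attained over $\bar\Q$.
\item If $M$ is hyperbolic, then $|\vol(\sigma)|=\vol M$ exactly when $\sigma$
is discrete and faithful. Such $\sigma$ exist, and by local rigidity the
component of each is its conjugacy class. We call them \emph{holonomies}.
\end{itemize}

\subsection{Chern classes}\label{chern}
For a ring $R$ in which $\ell$ is invertible, the second Chern class gives
homomorphisms
\[c_\ell:H_3(\SL(R);\Z)\to H^1(R;\Z/\ell^n(2)),\]
natural in $R$ and compatible as $n$ varies \cite{Sou}. For a number field
$F\subset\C$ put $V_F=H_3(\SL(F);\Q)=K_3(F)\otimes\Q$.

\begin{thmquote}[Levine \cite{Lev}, Merkurjev--Suslin \cite{MS}]
For each prime $\ell$, the map
$c_\ell:V_F\otimes\Q_\ell\to H^1(F;\Z_\ell(2))\otimes\Q$ is an isomorphism.
\end{thmquote}

The Borel regulator, suitably scaled, is a $\Q$-linear map $V_F\to\R$ taking
$\sigma_*[M]$ to $\vol(\sigma)$ for every $M$ and every $\sigma:G\to\SL_2(F)$;
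see \cite{NY}. We abbreviate $c_\ell(\sigma_*[M])$ to $c_\ell(\sigma)$.

\begin{lem}\label{rigid}
Let $X$ be a smooth, affine, geometrically connected, locally closed
$F$-subvariety of $\Hom(G,\SL_2)$. Let $\sigma\in X(F)$, and let
$\sigma'\in X(F')$ for a field $F'\supseteq F$. Then
$c_\ell(\sigma)=c_\ell(\sigma')$ in $H^1(F';\Z/\ell^n(2))$ for all $n$.
\end{lem}
\begin{proof}
The tautological representation gives compatible classes in
$H^1(X;\Z/\ell^n(2))$, and so a Galois invariant element of the torsion-free
group $H^1(X_{\bar F};\Z_\ell(2))$. The Frobenius weights on
$H^1(X_{\bar F};\Q_\ell)$ lie in $\{1,2\}$ \cite{Del}. After twisting they are
negative, so this element is zero. By the Hochschild--Serre sequence the
tautological classes are pulled back from $\operatorname{Spec}F$. Now evaluate
at the two points.
\end{proof}

\subsection{Volumes in finite covers}
The virtual volume of representations was introduced by Derbez, Liu and Wang
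\cite{DLW}, who constructed representations by gluing along tori. We need the
following sharp estimate.

\begin{prop}\label{virtvol}
Let $N$ be aspherical and $\epsilon>0$. There are a cover $N'$ of some finite
degree $n$ and a representation $\rho:\pi_1N'\to\SL_2(\bar\Q)$ with
$\vol(\rho)\geq n(v_3\|N\|-\epsilon)$.
\end{prop}
\begin{proof}
We may assume that $\|N\|>0$ and that $N$ is not hyperbolic. Let $T$ be the
union of the $m$ JSJ tori adjacent to a hyperbolic piece. Cutting along $T$
leaves hyperbolic pieces and graph manifolds. A piece $Y$ with $s$ boundary tori
has a holomorphic family of representations, parametrised by a neighbourhood of
$0\in\C^s$, whose eigenvalue characters on the boundary are $\exp(\pm u)$ up to
signs. Here $u\in H^1(\partial Y;\C)$ vanishes at the origin.

If $Y$ is hyperbolic, we take Thurston's deformations of the positively oriented
complete structure. Then $du$ is injective at $0$, and its image is spanned by
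the translation homomorphisms of the cusps \cite[Lemma 4.1]{NZ}. The Hermitian
form $i\int_{\partial Y}w\wedge\bar w$ is definite on this image, with a sign
independent of $Y$. If $Y$ is a graph manifold, we take the diagonal
representations $\exp(\pm w)$, with $w$ in a subspace of $H^1(Y;\C)$ which maps
isomorphically to the image of $H^1(Y;\C)$ in $H^1(\partial Y;\C)$. On this
image the Hermitian form vanishes.

The difference of the values of $u$ on the two sides of $T$ is a holomorphic map
$\delta$ from a neighbourhood of $0\in\C^{2m}$ to $H^1(T;\C)\cong\C^{2m}$. For a
vector in the kernel of $d\delta_0$, the contributions of the two sides of $T$
to the Hermitian form cancel. Its hyperbolic components therefore vanish. Every
torus has a hyperbolic side, so all its components vanish. Thus $\delta$ is a
local biholomorphism.

A proper analytic subset cannot contain an open subset of $iH^1(T;\R)$. So there
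are parameters arbitrarily near $0$ for which $\delta\in2\pi iH^1(T;\Q)$ and
$u\neq0$ on every cusp. The two representations of each torus group $P$ are then
diagonalisable, and conjugate on $qP$ for some $q\geq1$. Abelian subgroups of
$\Gamma$ are separable \cite{Ham}, so there is a finite regular cover $N'$ with
$\pi_1N'\cap P\subseteq qP$ for all $P$. Over $N'$ the flat bundles glue to give
a representation $\rho$.

Choose an equivariant map sending the lifts of the tori and of the graph
manifolds into the corresponding axes. On a hyperbolic piece use the developing
map of the incomplete structure, whose ends converge to these axes. Two
equivariant maps into an axis are homotopic within it, so the maps can be
matched without changing the volume. Hence $\vol(\rho)/n$ is the total volume of
the deformed hyperbolic pieces, which tends to $v_3\|N\|$ as the parameter tends
to $0$ \cite{NZ}. Finally, move $\rho$ within its component to a point over
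$\bar\Q$.
\end{proof}

\section{Fibred classes}
In this section $N$ is hyperbolic. Then $x_N$ is a norm with a rational
polyhedral unit ball, and the fibred classes form the open cones on certain
top-dimensional faces \cite{Thu86}. Pulling back to a finite cover multiplies
the norm by the degree \cite{Gab}. We also use the following.

\begin{thmquote}[Agol \cite{Ago08,Ago13}, Haglund--Wise \cite{HW}]
Let $N$ be a closed hyperbolic 3-manifold.
\begin{itemize}
\item $N$ has a fibred finite cover with $b_1\geq2$. Each non-zero class in
$H^1(N;\Z)$ lies in the closure of a fibred cone in some finite cover.
\item Each quasiconvex subgroup of $\Gamma$ is a retract of a finite index
subgroup.
\item Some finite index subgroup of $\Gamma$ is a retract of a finite index
subgroup of a finitely generated right-angled Artin group.
\end{itemize}
\end{thmquote}

\subsection{Fibred classes in hyperplanes}
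The next result will let us verify the hypothesis of Proposition \ref{indep}.

\begin{prop}\label{hyperplane}
There is a finite cover $N'$ of $N$ such that every element of $H_1(N';\Z)$ is
killed by an integral fibred class. The same then holds in all finite covers of
$N'$.
\end{prop}
\begin{proof}
The last assertion follows by pulling back classes. We may assume that
$b_1(N)\geq2$ and that $N$ has a fibred class $\phi_0$. For each finite index
subgroup $\Gamma'$, with cover $N'$, let $X(N')$ be the set of
$h\in H_1(N';\R)$ with $h(\phi_0)=1$ which vanish on no fibred class. The latter
condition says that $h\geq0$ or $h\leq0$ on each fibred cone, so $X(N')$ is
compact. It suffices to show that some $X(N')$ is empty. If not, we can choose
elements $h\in X(N')$, for all $\Gamma'$, compatible under pushing forward. For
integral classes $\alpha,\beta$ in any cover,
\begin{equation}\label{sign}
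x(\alpha+\beta)=x(\alpha)+x(\beta)\quad\Longrightarrow\quad
h(\alpha)h(\beta)\geq0.
\end{equation}
Indeed, in a further cover $\alpha+\beta$ lies in the closure of a fibred cone,
and the equality forces $\alpha$ and $\beta$ to lie there too.

The vertices of the unit ball of $x_N$ span $H^1(N;\R)$ and are not fibred. So
there is a connected norm-minimising surface $S\subset N$, not a fibre, with
$h(S)>0$. Being non-separating and not a fibre, $S$ is quasi-Fuchsian, by work
of Thurston and Bonahon \cite{Bon}. Let $C=\pi_1S$ be the stabiliser of a lift
$\tilde S\subset\mathbb H^3$. Give each component $S'$ of the preimage of $S$ in
a finite cover the \emph{weight} $h(S')$. The weight of $S'$ is the sum of the
weights above it in any further cover. The preimage of $S$ is norm-minimising,
so all weights are non-negative by \eqref{sign}.

By ping-pong (see \cite{BC}) there is $D$ such that, if
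$d(\tilde S,\gamma\tilde S)>D$, then $C$ and $\gamma C\gamma^{-1}$ generate a
quasiconvex free product. This is a retract of a finite index subgroup
$\Gamma_\gamma$. In the corresponding cover, $\tilde S$ and $\gamma\tilde S$
project to copies $S_1,S_2$ of $S$. The retraction gives a map from this cover
to $S$ with degree $1$ on $S_1$ and degree $-1$ on $S_2$. Any surface
representing $S_1-S_2$ maps to $S$ with degree two, so
$x(S_1-S_2)=2|\chi(S)|=x(S_1)+x(S_2)$. By \eqref{sign}, one of $S_1,S_2$ has
weight zero. The same applies to each conjugate of $\Gamma_\gamma$. Thus if
$\Gamma'$ lies in the normal core of $\Gamma_\gamma$, there is no $g\in\Gamma$
such that $g\tilde S$ and $g\gamma\tilde S$ both project to components of
positive weight in $N'$.

Fix $R>D$. Only finitely many double cosets $C\gamma C$ satisfy
$d(\tilde S,\gamma\tilde S)\leq R$. So in some cover $N'$, the union $\Sigma$ of
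the components of positive weight has the following property: two of its lifts
within distance $R$ of each other are within distance $D$. The lifts separating
the endpoints of a path of length at most $R$ are nested, and the outermost two
are within distance $D$. Distinct lifts of $S$ are a definite distance apart, so
their number is bounded independently of $R$. Hence a closed 1-form $\eta$ dual
to $\Sigma$, supported in a fixed thin collar, has integral at most $B$ in
modulus along all such paths, where $B$ is independent of $R$.

Represent $\phi_0$ by a nowhere vanishing closed form $\omega$ on $N$, and
choose a vector field $\xi$ with $\omega(\xi)=1$. Average $\eta$ along the flow
of $\xi$ for time $R/\max|\xi|$. We obtain a cohomologous form $\bar\eta$ with
$|\bar\eta(\xi)|\leq B\max|\xi|/R$. For large $R$ the form
$\omega-\bar\eta/h(S)$ vanishes nowhere. But $h(\Sigma)=h(S)$, so $h$ kills its
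class, a contradiction.
\end{proof}

\subsection{The rational $p$-series}
Fix a prime $p$. For a finitely generated group $B$ put $B_0=B$, and let
$B_{i+1}$ be the kernel of $B_i\to(H_1(B_i;\Z)/\text{torsion})\otimes\F_p$. This
series was studied by Koberda and Suciu \cite{KS}. It is preserved by all
homomorphisms.

\begin{lem}\label{series}
Let $\cO_\p$ be the ring of integers of a finite extension of $\Q_p$, and let
$\hat\rho:\hat\Gamma\to\SL_2(\cO_\p)$ be a homomorphism. There is a finite index
subgroup $\Gamma_0\leq\Gamma$ whose rational $p$-series satisfies
$\hat\rho(\bigcap\hat\Gamma_i)=1$.
\end{lem}
\begin{proof}
Let $W$ be a right-angled Artin group. Let $B$ be a finite index normal subgroup
preserved by each of the retractions which kill one standard generator. We claim
that every homomorphism from $B$ to a finite $p$-group kills some $B_j$. By
induction on the order of the image, it is enough to show that every
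$\alpha:B_i\to\Z/p$ kills some $B_j$.

We prove this by induction on the number of generators of $W$. Let $r:W\to W'$
kill one generator, and put $B'=B\cap W'=r(B)$. Then $B_j\cap W'=B'_j$. By
induction, for large $j$ each of the finitely many $W$-conjugates of $\alpha$
kills $B_j'$. Now $W$ is an HNN extension of $W'$, and we have shown that
$\alpha$ kills all vertex stabilisers for the action of $B_j$ on the Bass--Serre
tree. So $\alpha|_{B_j}$ factors through a free group, and therefore kills
$B_{j+1}$. This proves the claim.

Let a finite index subgroup $\Gamma'\leq\Gamma$ be a retract of a finite index
subgroup $W_1\leq W$. Extend $\hat\rho|_{\Gamma'}$ to $W_1$ by the retraction.
Choose a fully invariant finite index subgroup $B$ of $W$, contained in $W_1$,
on which this extension is trivial modulo $\p$. Its image modulo each $\p^n$ is
a $p$-group, so $\Gamma_0=\Gamma'\cap B$ has the required property.
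\end{proof}

\subsection{Simultaneous fibring}
We need a version of Agol's criterion which fibres two manifolds at once and
uses only a prescribed part of their cohomology. The proof follows the method of
Kielak \cite{Kie}; compare also Okun and Schreve \cite{OS}.

\begin{prop}\label{simult}
Let $L$ be finitely generated, with normal subgroups $L=L_0\geq L_1\geq\cdots$
of finite index and normal subgroups $K_0\geq K_1\geq\cdots$ with trivial
intersection. Suppose that $K_i\leq L_{i+1}$ and that $L_i/K_i$ is free abelian.
Let $G,\Gamma\leq L$ be closed hyperbolic 3-manifold groups, and let
$\theta_0:L_0/K_0\to\R$ be an injective homomorphism. Then for some $i$,
$\theta_0|_{L_i}$ is a limit of homomorphisms $L_i/K_i\to\R$ whose restrictions
to $G\cap L_i$ and $\Gamma\cap L_i$ are both fibred.
\end{prop}
\begin{proof}
Put $K_{-1}=L$. Each $K_{j-1}/K_j$ is a subgroup of $L_j/K_j$, so $L$ is
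residually poly-$\Z$ and satisfies the Atiyah conjecture \cite{Sch}. Thus $\Q L$
lies in the Linnell division ring. Write $\cD(H)$ for the division subring
generated by a subgroup $H$. If $K\lhd H$, then $\cD(H)$ is the crossed product
$\cD(K)*H/K$ when $H/K$ is finite, and is its Ore localisation when $H/K$ is
free abelian of finite rank \cite[Chapter 10]{Luc}. In the second case an
injective $\theta:H/K\to\R$ embeds $\cD(H)$ in the division ring of series
$\sum y_hh$, where $y_h\in\cD(K)$ and $h$ runs over coset representatives with
$\theta(h)\to\infty$. We call such a series the \emph{$\theta$-expansion}.

Choose finite, non-empty, $L$-invariant sets $\Theta_j$ of injective
homomorphisms $L_j/K_j\to\R$, with $\Theta_0=\{\theta_0\}$. We define
$L$-invariant subrings $R^i_j\subseteq\cD(K_j)$ for $-1\leq j\leq i$, starting
from $R^i_i=\Q K_i$. Given $R^i_j$, let $S$ be the ring generated by $R^i_j$ and
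$K_{j-1}$. Let $T\supseteq S$ be the ring of elements of $\cD(K_{j-1})$ whose
$\theta$-expansions have coefficients in $R^i_j$ for all $\theta\in\Theta_j$.
Let $R^i_{j-1}$ be the rational closure of $S$ in $T$: the set of entries of
inverses of matrices over $S$ which are invertible over $T$. This is a subring,
and it is closed under taking those inverses which exist in $T$. The rings
$R^i_j$ increase with $i$.

\emph{Step 1: $\bigcup_iR^i_{-1}=\cD(L)$.} An element of $R^i_{j-1}$ is a unit
as soon as its finitely many leading coefficients, one for each
$\theta\in\Theta_j$, are units in $R^i_j$. The support of a non-zero
$y\in\Q K_i$ injects into $K_i/K_{i'}$ for some $i'$. Its iterated leading
coefficients in $\Q K_{i'}$ are then monomials, so $y$ is a unit in $R^{i'}_i$.
By descending induction on $j$, each non-zero element of $R^i_j$ is a unit in
some $R_j^{i'}$. Hence the union is a division ring containing $\Q L$.

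\emph{Step 2.} Fix $i$. For real numbers $c=(c_{j+1},\dots,c_i)$, consider the
homomorphisms $\psi=\sum_{l>j}c_l\theta_l$ on $L_i$, where $\theta_l\in\Theta_l$.
Call $c$ generic if they are all injective on $(K_j\cap L_i)/K_i$. In this case
let $\cN_j(c)$ be the set of elements of $\cD(K_j)$ whose components in
$\cD(K_j\cap L_i)$ have $\psi$-expansions with coefficients in $\Q K_i$, for all
these $\psi$. This is an $L$-invariant ring containing $K_j$. We claim that each
finite subset of $R^i_j$ lies in $\cN_j(c)$ for some generic $c$. Moreover, if
$j<i$ then $c_{j+1}$ can be taken arbitrarily large with the other entries
fixed.

The case $j=i$ is trivial, and we pass from $j$ to $j-1$. The given subset
consists of entries of $A^{-1}$, for a matrix $A$ over $S$ invertible over $T$.
For $\theta\in\Theta_j$, truncating the $\theta$-expansion of $A^{-1}$ gives an
equation $AB_\theta=1-E_\theta$ over $S$, in which every term $yh$ of $E_\theta$
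has $\theta(h)>0$. Choose $c'=(c_{j+1},\dots,c_i)$ so that $\cN_j(c')$ contains
the coefficients of all the $B_\theta$ and $E_\theta$. Then $(c_j,c')$ is
generic for all but countably many $c_j$.

Let $\psi=c_j\theta+\sum_{l>j}c_l\theta_l$. Use a transversal $g_1,\dots,g_n$ to
write elements of $\cD(K_{j-1})$ as matrices over $\cD(K_{j-1}\cap L_i)$. Since
$\theta$ kills $K_j$, the $(a,b)$ entry of a term $yh$ with $y\in\cN_j(c')$ has
a $\psi$-expansion with coefficients in $\Q K_i$. On its support, $\psi$ is at
least
\[c_j\big(\theta(h)+\theta(g_a)-\theta(g_b)\big)-O(1),\]
where the constant is independent of $c_j$. The terms $\theta(g_a)-\theta(g_b)$
telescope in matrix products. So for large $c_j$ the series
$B_\theta\sum_mE_\theta^m$ converges to the $\psi$-expansion of $A^{-1}$, and
has coefficients in $\Q K_i$. This proves the claim.

\emph{Step 3.} The $L^2$-Betti numbers of $G$ and $\Gamma$ vanish, so the chain
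complexes of both manifolds are contractible over $\cD(L)$ \cite{Luc}. Apply
Steps 1 and 2 to the entries of two chain contractions. We obtain $i$, and
homomorphisms $\psi=c_0\theta_0+\psi'$ with $\psi'$ fixed and $c_0$ arbitrarily
large, such that $G$ and $\Gamma$ have zero homology with coefficients in
$\Nov(L_i,\psi)\otimes_{\Q L_i}\Q L$. Here $\Nov$ denotes the Novikov completion
of the rational group ring. The series supported on $G$ form a direct summand of
this $G$-module. By Shapiro's lemma,
\[H_*(G\cap L_i;\Nov(G\cap L_i,\psi))=0.\]
By Sikorav's theorem (see \cite{Kie}), $\psi$ lies in the
Bieri--Neumann--Strebel invariant of $G\cap L_i$, so it is fibred
\cite[Theorem E]{BNS}. The same holds for $\Gamma$. Finally divide $\psi$ by
$c_0$.
\end{proof}

\section{Twisted Alexander polynomials}\label{alex}
Let $M$ be hyperbolic and $K$ a field of characteristic zero. Fix a Zariski
dense $\sigma:G\to\SL_2(K)$, a homomorphism from $G$ to a finitely generated
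free abelian group $\Lambda$, and $k\geq1$. Let $C_*$ be the cellular chain
complex of $M$ with coefficients in $\Sym^k\sigma\otimes K[\Lambda]$. As
$\Sym^k\sigma$ is absolutely irreducible, $H_0$ and $H_3$ vanish after
specialising at any maximal ideal. So $C_*$ is the sum of a contractible complex
and a map between projective modules of equal rank in degrees $2$ and $1$. Its
Reidemeister torsion is therefore a Laurent polynomial
$\Delta_{M,k}\in K[\Lambda]$, defined up to $\pm\Lambda$ and compatible with
specialisation. For any $K[\Lambda]$-algebra $R$, it generates the zeroth
Fitting ideal of $H_1(C_*\otimes R)$.

Suppose that $\psi:\Lambda\to\Z$ restricts to a fibred class. The formula for
the torsion of a mapping torus gives
\begin{equation}\label{wang}
\Delta_{M,k}=\frac{\det(1-A_1)}{\det(1-A_0)\det(1-A_2)},
\end{equation}
where $A_j$ is the twisted monodromy on the $j$-chains of the fibre, and is
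homogeneous of positive $\psi$-degree. So the \emph{$\psi$-initial part} of
$\Delta_{M,k}$, meaning the sum of the terms on which $\psi$ is least, is a
single monomial with coefficient $\pm1$. The same holds for $-\psi$. Expanding
\eqref{wang} also shows that the coefficients of $\Delta_{M,k}$ lie in any ring
containing the entries of $\sigma$.

The one-variable specialisation $\Delta^\psi_{M,k}(t)$ thus has extreme
coefficients $\pm1$. For a primitive class it is the characteristic polynomial
of the monodromy on the first twisted homology of the fibre. The fibre group is
Zariski dense, so its other twisted homology groups vanish. Hence
$\Delta^\psi_{M,k}$ has degree $(k+1)x_M(\psi)$.

\begin{thmquote}[M\"uller \cite{Mul}, M\"uller--Pfaff \cite{MP}]
Let $\sigma$ be a holonomy of a closed hyperbolic 3-manifold $M$. As
$k\to\infty$,
\[\log|\Delta_{M,k}(1)|=\frac{\vol M}{4\pi}k^2+O(k).\]
Moreover, the least eigenvalue of the Hodge Laplacian on forms with values in
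$\Sym^k\sigma$, with its canonical Hermitian metric, tends to infinity.
\end{thmquote}

\begin{prop}\label{compare}
Let $M,N$ be hyperbolic of equal volume, with integral fibred classes $\psi$ and
$\phi$. Twist by their holonomies. If $\Delta^\phi_{N,k}$ divides
$\Delta^\psi_{M,k}$ for all $k\geq1$, then $x_M(\psi)=x_N(\phi)$.
\end{prop}
\begin{proof}
The quotient $P_k$ has extreme coefficients $\pm1$ and degree $(k+1)\delta$,
where $\delta=x_M(\psi)-x_N(\phi)\geq0$. Since the volumes agree,
$\log|P_k(1)|\leq Ck$ for a constant $C$.

Fix $R\geq1$, and let $\omega$ be a closed form representing $\psi$. Twisting by
$t^\psi$ replaces $d$ with $d+(\log t)\,\omega\wedge$. When
$|\log|t||\leq R$, this changes $d+d^*$ by an operator of norm at most
$2(R+\pi)\max|\omega|$. So for large $k$ the twisted cohomology vanishes for all
these $t$, and every root $\alpha$ of $P_k$ has $|\log|\alpha||>R$. Now
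$\sum\log|\alpha|=0$ and $|1-\alpha|\geq\frac12\max(1,|\alpha|)$. Therefore
\[Ck\geq\log|P_k(1)|\geq(k+1)\,\delta\,(R/2-\log2).\]
As $R$ is arbitrary, $\delta=0$.
\end{proof}

\section{Theorems}
We now prove the results of the introduction, beginning with the two halves of
the first theorem.

\begin{theorem}\label{gromov}
Let $N$ be aspherical with $\|N\|>0$. For any $M$ and any homomorphism
$\Phi:\hat G\to\hat\Gamma$, we have $\deg\Phi\in\Z$ and
$|\deg\Phi|\cdot\|N\|\leq\|M\|$.
\end{theorem}

\begin{theorem}\label{thurston}
Let $M$ and $N$ be hyperbolic of equal volume. Every homomorphism
$\hat G\to\hat\Gamma$ of non-zero degree is an isomorphism.
\end{theorem}

The argument has three stages. We first pull a representation of $\Gamma$ back
to $G$ at a well chosen prime, and show that its volume is multiplied by the
degree. When the volumes agree, the holonomy of $N$ thus pulls back to that of
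$M$. We then show that the twisted Alexander polynomials of $N$ divide those of
$M$. Finally we fibre both manifolds at once, and use Proposition \ref{compare}
to see that the fibres have equal genus.

\subsection{Integrality of the degree}
The idea of transporting representations and comparing their volumes is taken
from Liu \cite{Liu25}. We avoid the $p$-adic regulator by reducing modulo $\p$
and using Chern classes at primes $\ell\neq p$.

\begin{prop}\label{transport}
Let $N$ be aspherical, let $\rho:\Gamma\to\SL_2(\bar\Q)$ have non-zero volume,
and let $\Phi:\hat G\to\hat\Gamma$ have degree $d$. Then $d\in\Z$. Furthermore,
there are a number field $F\subset\C$, a prime $\p$ of $F$ and a representation
$\sigma:G\to\SL_2(F)$ such that:
\begin{enumerate}
\item $\vol(\sigma)=d\vol(\rho)$;
\item $\rho$ is defined over $F$ and extends to
$\hat\rho:\hat\Gamma\to\SL_2(\cO_\p)$, where $\cO_\p$ is the ring of integers of
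$F_\p$;
\item $\sigma$ and $\hat\rho\Phi|_G$ lie on a common geometrically connected
$F$-subvariety of $\Hom(G,\SL_2)$.
\end{enumerate}
\end{prop}
\begin{proof}
Partition $\Hom(G,\SL_2)$ over $\bar\Q$ into finitely many smooth, connected,
affine, locally closed subvarieties $X_i$. Choose $F$ so that $\rho$ and the
$X_i$ are defined over $F$, and each $X_i$ has an $F$-point $\sigma_i$. Put
$\beta=\rho_*[N]$ and $\beta_i=\sigma_{i*}[M]$ in $V_F$. Then $\beta\neq0$,
since its regulator is non-zero.

Let $\mathcal L$ be a finite non-empty set of primes. Choose a ring of
$S$-integers $R\subset F$ in which they are invertible, and which contains the
entries of $\rho$ and of all the $\sigma_i$. For $\ell\in\mathcal L$ set
\[\xi_{i,\ell}=c_\ell(\sigma_i)-d_\ell\,c_\ell(\rho)\in H^1(R;\Z_\ell(2)).\]
By Lemma \ref{cheb} there is a prime $\p$ of $R$ at which every $\xi_{i,\ell}$
of infinite order is non-zero. Let $\kappa$ be its residue field.

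The representation $\sigma'=\hat\rho\Phi|_G:G\to\SL_2(\cO_\p)$ is an
$F_\p$-point of some $X_i$. By Lemma \ref{rigid},
$c_\ell(\sigma')=c_\ell(\sigma_i)$ over $F_\p$. The group
$H^1(\cO_\p;\Z/\ell^n(2))=H^1(\kappa;\Z/\ell^n(2))$ injects into
$H^1(F_\p;\Z/\ell^n(2))$, so this equality also holds over $\kappa$. On the
other hand, the definition of degree gives
\[\sigma'_*[M]=d\cdot\rho_*[N]\quad\text{in }H_3(\SL_2(\kappa);\Z).\]
So for this $i$ and all $\ell\in\mathcal L$, the class $\xi_{i,\ell}$ vanishes
at $\p$. It is therefore torsion. By the theorem in Section \ref{chern},
$\beta_i=d_\ell\beta$ in $V_F\otimes\Q_\ell$.

Since $\beta$ and $\beta_i$ lie in $V_F$, the $d_\ell$ for $\ell\in\mathcal L$
all equal one rational number. As $\mathcal L$ was arbitrary, this number equals
$d_\ell\in\Z_\ell$ for every $\ell$. So $d$ is an integer. Take
$\sigma=\sigma_i$ and apply the Borel regulator to $\beta_i=d\beta$.
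\end{proof}

\begin{proof}[Proof of Theorem \ref{gromov}]
Take $N'$ and $\rho$ from Proposition \ref{virtvol}, with $\epsilon<v_3\|N\|$.
Let $M_j$ and $\Phi_j$ be as in Lemma \ref{degree}. By Proposition
\ref{transport}, each $\deg\Phi_j$ is an integer and
$|\deg\Phi_j|\vol(\rho)\leq v_3\|M_j\|$. Summing over $j$ shows that
$\deg\Phi\in\Z$ and
\[|\deg\Phi|\cdot n(v_3\|N\|-\epsilon)\leq nv_3\|M\|.\]
Now let $\epsilon\to0$.
\end{proof}

We also obtain the profinite form of a finiteness theorem of Soma \cite{Som}, by
the argument of Reznikov \cite{Rez}.

\begin{clly}
For each $M$, there are only finitely many hyperbolic $N$ admitting a
homomorphism $\hat G\to\hat\Gamma$ of non-zero degree.
\end{clly}
\begin{proof}
By Proposition \ref{transport}, $d\vol N$ is one of the finitely many volumes of
representations of $G$. Volumes of hyperbolic 3-manifolds are bounded away from
zero, so $d$ is bounded. Only finitely many hyperbolic 3-manifolds have a given
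volume \cite[Chapter 6]{Thu78}.
\end{proof}

\subsection{Division of Alexander polynomials}
Let $A=H_1(N;\Z)/\text{torsion}$. The homomorphism $\Phi$ maps $G$ into
$\hat A$, but not necessarily into $A$. This is the reason for Section
\ref{monomials}.

\begin{prop}\label{divide}
Let $M,N$ be hyperbolic, and suppose that each element of $H_1(N;\Z)$ is killed
by an integral fibred class. Let $\Phi:\hat G\to\hat\Gamma$ be surjective, and
let $\hat\rho:\hat\Gamma\to\SL_2(\cO_\p)$ have Zariski dense image. Let
$\Lambda\leq\hat A$ be a finitely generated group containing $A$ and the image
of $G$. Twist by $\hat\rho|_\Gamma$ and $\hat\rho\Phi|_G$. Then $\Delta_{N,k}$
divides $\Delta_{M,k}$ in $\bar\Q_p[\Lambda]$ for all $k\geq1$.
\end{prop}
\begin{proof}
By Section \ref{alex}, $\Delta_{N,k}$ lies in $\cO[A]$, and its $\phi$-initial
part is a monomial with unit coefficient for every integral fibred class $\phi$.
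By Gauss's lemma the same holds for each irreducible factor $f$, suitably
scaled. Using both $\phi$ and $-\phi$, we see that $\bar f$ has at least two
terms. Every factor of $\bar f$ has monomial $\phi$-initial part. So no factor
is a binomial $1-cz^a$, since we may choose $\phi$ with $\phi(a)=0$. Hence
Proposition \ref{indep} applies to $f$.

Let $\Delta'$ be a maximal product of irreducible factors of $\Delta_{N,k}$,
counted with multiplicity, such that $\Delta_{M,k}=\Delta'g$ for some
$g\in\bar\Q_p[\Lambda]$. Suppose that $\Delta_{N,k}/\Delta'$ has an irreducible
factor $f$, and let $\chi:A\to\cO^\times$ be a zero of $f$. We will show that
$g(\chi)=0$. Then $f$ divides $g$, which is a contradiction.

Choose a finite extension $K/\Q_p$ over which everything is defined, and put
$R=\cO_K[[y_1,\dots,y_b]]$. The character $z_j\mapsto\chi(z_j)(1+y_j)$ extends
continuously to $\hat A$. Tensoring it with $\Sym^k\hat\rho$ gives a profinite
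$\hat\Gamma$-module $E$, which is a $\hat G$-module through $\Phi$. With finite
coefficients, a finitely presented group and its profinite completion have the
same first homology. So $\Phi$ induces surjections
$H_1(G;E/\mathfrak m^jE)\to H_1(\Gamma;E/\mathfrak m^jE)$, where $\mathfrak m$
is the maximal ideal of $R$. All the chain groups here are finite, so in the
limit we obtain a surjection $H_1(G;E)\to H_1(\Gamma;E)$ of $R$-modules.

Invert $p$ and compare Fitting ideals. We find that $\Delta_{N,k}$ divides
$\Delta_{M,k}$ in the domain $R[1/p]$. Since $K[A]$ embeds in this ring, we may
cancel $\Delta'$ to get $g\in fR[1/p]$. Setting $y=0$ gives $g(\chi)=0$.
\end{proof}

\subsection{Manifolds of equal volume}
\begin{proof}[Proof of Theorem \ref{thurston}]
By Theorem \ref{gromov} the given $\Phi$ has degree $\pm1$, so it is surjective.
Apply Proposition \ref{transport} to a holonomy $\rho$ of $N$. The resulting
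$\sigma$ has $|\vol(\sigma)|=\vol M$, so it is a holonomy of $M$. Its component
is a conjugacy class, so $\hat\rho\Phi|_G$ is conjugate to $\sigma$ over
$\bar\Q_p$. In particular $\hat\rho\Phi|_G$ is faithful, as is
$\hat\rho|_\Gamma$.

Choose a cover of $N$ by Proposition \ref{hyperplane}, and apply Lemma
\ref{series} to it to obtain the series $\Gamma_0\geq\Gamma_1\geq\cdots$. Put
$G_i=G\cap\Phi^{-1}(\hat\Gamma_i)$. The corresponding covers $M_i$ and $N_i$
have equal degrees, hence equal volumes, and $\Phi$ maps $\hat G_i$ onto
$\hat\Gamma_i$. Let $A_i=H_1(N_i;\Z)/\text{torsion}$, and let $\mathcal K_i$ be
the kernel of $\hat\Gamma_i\to\hat A_i$. Then
$\mathcal K_{i+1}\leq\mathcal K_i\leq\hat\Gamma_{i+1}$, so $\hat\rho$ kills
$\bigcap\mathcal K_i$. Therefore both $G_0$ and $\Gamma_0$ embed in
$\hat\Gamma_0/\bigcap\mathcal K_i$.

Let $L$ be the abstract subgroup which they generate there. Let $L_i$ and $K_i$
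be its intersections with the images of $\hat\Gamma_i$ and $\mathcal K_i$. These
satisfy the hypotheses of Proposition \ref{simult}. The group
$\Lambda_i=L_i/K_i$ is a finitely generated subgroup of $\hat A_i$, containing
$A_i$ and the image of $G_i$. We claim that
\begin{equation}\label{norms}
x_{M_i}(\psi)=x_{N_i}(\psi)\quad\text{for all $i$ and all }
\psi\in\Hom(\Lambda_i,\R).
\end{equation}

Suppose first that $\psi$ is integral and fibred on both manifolds. By
Proposition \ref{divide}, $\Delta^\psi_{N_i,k}$ divides $\Delta^\psi_{M_i,k}$
over $\bar\Q_p$. These polynomials may be computed from $\rho$ and $\sigma$, so
they have coefficients in $F$ and the division holds over $F\subset\C$.
Proposition \ref{compare} gives \eqref{norms}. By homogeneity, continuity and
openness of the fibred cones, it holds for every real $\psi$ which is fibred on
both manifolds.

Next let $\psi$ be injective. By Proposition \ref{simult}, applied to $L_i$, its
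restriction to some $L_j$ is a limit of classes of the kind just treated. So
\eqref{norms} holds for this restriction, and dividing by the common covering
degree gives it for $\psi$. Injective homomorphisms are dense, and the claim
follows.

Since $x_{M_i}$ is a norm, \eqref{norms} shows that any $\psi$ vanishing on
$A_i$ vanishes on $G_i$. As $\Lambda_i/A_i$ is torsion-free, the image of $G_i$
in $\hat A_i$ lies in $A_i$.

By Proposition \ref{simult} we may now choose $i$ and an integral $\psi$ on
$\Lambda_i$ which is fibred on both $M_i$ and $N_i$. By the last paragraph, the
two maps $\hat G_i\to\hat\Z$ and $\hat\Gamma_i\to\hat\Z$ induced by $\psi$
commute with $\Phi$. In particular they have the same image, and after rescaling
both classes are primitive. Their kernels are the profinite completions of the
two fibre groups, and $\Phi$ maps the first onto the second. By \eqref{norms}
the fibres have the same genus. Finitely generated profinite groups are Hopfian,
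so this surjection is an isomorphism. The kernel of $\Phi$ lies in the completed
fibre group of $M_i$, and is therefore trivial.
\end{proof}

The corollary in the introduction follows. Lemma \ref{degree} provides a
homomorphism of degree one, so $\vol M\geq\vol N$. If equality holds then
$\hat G\cong\hat\Gamma$. By \cite{Xu26}, lattices in $\mathrm{PSL}_2(\C)$ with
isomorphic profinite completions are isomorphic, and Mostow rigidity gives the
isometry.

\subsection{A degree which is not realised}
Our example exploits the fact that commutator length is bounded in $\hat\Gamma$
but not in $\Gamma$.

\begin{theorem}
There are an aspherical $M$ and a hyperbolic $N$ such that some homomorphism
$\hat G\to\hat\Gamma$ has degree one, while every map $M\to N$ has degree zero.
\end{theorem}
\begin{proof}
Let $E$ be the exterior of the figure-eight knot, with meridian $m$. Let $N$ be
a hyperbolic homology sphere obtained by filling $E$ along a slope $s=1/n$.
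Since $\Gamma$ is perfect, a theorem of Nikolov and Segal \cite{NS} gives
$g\geq1$ such that every element of $\hat\Gamma$ is a product of $g$
commutators.

For $j\geq2$ let $k$ be the curve of slope $jm+s$ on a concentric torus inside
the filling solid torus. Its exterior $C$ in that solid torus is a cable space.
If $\mu$ is the meridian of $k$, then $H_1(C)$ has basis $m,\mu$. In this group
$s=j\mu$, and $k$ has a longitude $\lambda=jm$. Let $\Sigma$ be the surface of
genus $g$ with one boundary component, and put
\[M=E\cup C\cup(\Sigma\times S^1),\]
gluing $\partial\Sigma$ to $\lambda$ and $S^1$ to $\mu$. The pieces are
aspherical with incompressible boundary, so $M$ is aspherical.

Collapsing the circle factor gives a map $M\to N\cup_k\Sigma$ which takes $[M]$
to $[N]$. Write $k$ as a product of $g$ commutators in $\hat\Gamma$. This
extends the inclusion $\Gamma\to\hat\Gamma$ to $\pi_1(N\cup_k\Sigma)$, and the
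resulting homomorphism $\hat G\to\hat\Gamma$ has degree one.

Now let $f:M\to N$ be a map. The group $\Gamma$ is torsion-free, and its
non-trivial elements have cyclic centralisers. The Seifert fibre of $C$ is
central in $\pi_1C$, with quotient $\Z*\Z/j$. So $f_*\pi_1C$ is cyclic, whether
or not $f_*$ kills the fibre. Hence $f_*(m)^j=f_*(\lambda)$ is a product of $g$
commutators, and $f_*(m)$ has stable commutator length at most $g/j$. In a
torsion-free hyperbolic group, the stable commutator lengths of non-trivial
elements are bounded away from zero \cite{CF}. So if $j$ is large enough, in
terms of $N$ and $g$ alone, then $f_*(m)=1$.

It follows that $f_*$ kills $\pi_1E$. Hence it kills $s$, then $\mu$, and so all
of $\pi_1C$. Thus $f_*$ factors through the fundamental group of the closed
surface $\Sigma/\partial\Sigma$. Since $N$ is aspherical, $f$ has degree zero.
\end{proof}

\end{document}
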